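# The stochastic Lorenz equation has no polynomial strong convergence rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal strong approximation error for a class of SDEs with conservative polynomial drift and linearly growing noise. The class contains the Lorenz, Lorenz 96 and Galerkin Navier–Stokes equations with diagonal multiplicative noise. With $N$ evaluations of the noise on average, the smallest possible $L^p$ error is $\exp(-\Theta((\log\log N)^2))$. The lower bound holds for all adaptive algorithms, even if they are given exact iterated integrals of any fixed order. The tamed Milstein method, with its output projected onto a ball, attains the upper bound. This answers two questions of Müller-Gronbach and Yaroslavtseva.

## 1. Introduction

### 1.1 Previous results

Following the tamed Euler method [12], Wang and Gan [21] proved that the tamed Milstein method has strong order one for superlinear, one-sided Lipschitz drifts. The classical orders are now known for many explicit schemes under global monotonicity conditions [17, 20]. The quadratic nonlinearities of fluid mechanics violate these conditions. A standard test case is the stochastic Lorenz equation
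$$
\begin{aligned}
dx&=\alpha_1(y-x)\,dt+\beta_1x\,dW^1,\\
dy&=(\alpha_2x-y-xz)\,dt+\beta_2y\,dW^2,\\
dz&=(xy-\alpha_3z)\,dt+\beta_3z\,dW^3 .
\end{aligned}\tag{1}
$$

*Upper bounds.* Hutzenthaler and Jentzen proved strong convergence of a tamed scheme for (1), without a rate [13, §4.4]. They obtained rate $1/2$ when the noise coefficient is bounded instead [14, §3.1.2]. For the 2D Navier–Stokes equations with linearly growing noise, Bessaih and Millet [2] obtained every negative power of $\log N$.

*Lower bounds.* There are specially constructed SDEs with smooth bounded coefficients for which no polynomial rate is achieved by the Euler scheme [9], by any nonadaptive method [15, 8], or by any adaptive method [22]. Their coefficients have derivatives of superpolynomial growth.

Müller-Gronbach and Yaroslavtseva [19] constructed a seven-dimensional example with linearly growing derivatives. Its solution has only finitely many moments, the lower bound holds only at the critical moment, and an adaptive method restores order one. They asked whether a subpolynomial rate can persist for adaptive methods, and whether it can occur when all moments are finite.

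We show that both happen for equation (1).

### 1.2 New results

Fix $T>0$ and an integer $q\ge1$. Let $\mathbf S_t$ be the collection of all iterated Stratonovich integrals of order at most $q$ of the path $(s,W_s)_{s\le t}$.

An *algorithm of cost $N$* evaluates $\mathbf S$ at finitely many times in $[0,T]$ and returns an output $\widehat X$. Each evaluation time, the decision to stop, and the output are measurable functions of the previous answers and of an independent random seed. The expected number of evaluations is at most $N$.

For $q=1$ this is the usual adaptive model. Larger $q$ covers Itô–Taylor schemes of any order with exact Lévy areas and higher integrals. Let $e_p(N)$ be the infimum of $\|X_T-\widehat X\|_{L^p}$ over algorithms of cost $N$.

By *diagonal noise* we mean a term $\beta_iX^i\,dW^i$ in each coordinate, with every $\beta_i\neq0$.

**Theorem 1.** *Consider any of the following equations.*

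* *(a) Equation (1), with $\alpha_1\alpha_2\beta_1\beta_2\beta_3\ne0$ and initial value off the $z$-axis.*
* *(b) Lorenz 96 in dimension $n\ge4$, with diagonal noise and an initial value whose coordinates are nonzero.*
* *(c) The Galerkin truncation of the 2D Navier–Stokes equations on $\mathbb T^2$ to the modes $0<|k|_\infty\le K$, $K\geq2$, with diagonal noise in the real Fourier coordinates and an initial value whose coordinates are nonzero.*
* *(d) The untruncated 2D Navier–Stokes equations on $\mathbb T^2$, without the zero-mean constraint, with the finite-rank linear noise and smooth initial values given in Section 7.3.*

*Then $\sup_{t\le T}|X_t|$ has finite moments of all orders. There is $C$ such that, for all large $N$, every algorithm of cost $N$ satisfies*
$$
\mathbb P\big(|X_T-\widehat X|\ge1\big)\ge e^{-C(\log\log N)^2}. \tag{2}
$$
*For every $p\in[1,\infty)$ there is $c>0$ such that, for all large $N$,*
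$$
e^{-C(\log\log N)^2}\le e_p(N)\le e^{-c(\log\log N)^2}. \tag{3}
$$

So mean-square accuracy $\varepsilon$ costs $\exp\exp\big(\Theta(\sqrt{\log(1/\varepsilon)})\big)$ evaluations. This holds for every time horizon, every positive viscosity and arbitrarily weak noise.

The condition on the initial value in (a) is necessary, because on the $z$-axis the solution is a geometric Brownian motion. In (a)–(c) one may add an independent nondegenerate additive noise, and the conclusion then holds for every initial value. Thus uniform ellipticity does not restore a polynomial rate.

### 1.3 Method

Linear noise carries the solution to a large scale $\lambda$ with probability at least $e^{-C\log^2\lambda}$. We prove that at this scale nearby solutions separate at an exponential rate which is at least a fixed power of $\lambda$. Taking $\lambda$ to be a power of $\log N$, the noise on one unobserved interval of length $N^{-2}$ then changes $X_T$ by order one.

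Several ideas come from earlier work.

* Bedrossian, Blumenthal and Punshon-Smith [1] combined the shear forced by homogeneity with a Hörmander condition on tangent vectors to obtain positive Lyapunov exponents. We need a power-law, finite-time estimate for the nonlinear two-point motion.
* We prove that estimate in $L^2$, in the spirit of Furstenberg [7] and of enhanced dissipation [6].
* Resampling unobserved noise is the standard route to lower error bounds [15, 22].

A related effect of strong shear, the loss of strong completeness, is studied in [4].

## 2. The general theorem

Let $n\geq 2$ and fix weights $d_1,\dots,d_n>0$. Put
$$
\delta_\lambda x=(\lambda^{d_i}x_i)_i,\qquad \mathcal E=\sum_i d_ix_i\partial_i .
$$
The monomial vector field $x^{\mathbf a}\partial_i$ has *degree* $\mathbf a\cdot d-d_i$. We write $[U,V]=DV\,U-DU\,V$, so that $[\mathcal E,V]=(\deg V)V$ for homogeneous $V$. Consider
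$$
dX=(B+F)(X)\,dt+\sum_{k=1}^m\sigma_k(X)\circ dW^k,\qquad X_0=x_0, \tag{4}
$$
with polynomial coefficients satisfying three assumptions.

**(A1)** $B\ne0$ is homogeneous of degree $1$ and divergence free. It conserves a nonconstant weighted-homogeneous polynomial $H$ with $H>0$ off the origin. All monomials of $F$ and of the $\sigma_k$ have degree at most $0$.

**(A2)** $\mathcal E$ is a linear combination of $\sigma_1,\dots,\sigma_m$.

**(A3)** Let $\mathfrak g$ be the Lie algebra generated by $B$ and the degree-zero parts $\sigma_k^0$ of the $\sigma_k$. There is a nonzero polynomial $P$ such that
$$
\{(V(x),DV(x)v):V\in\mathfrak g\}=\mathbb R^{2n}\quad\text{whenever }P(x)\ne0,\ v\ne0 .
$$

The Itô–Stratonovich correction has degree at most $0$, so these assumptions do not depend on the convention.

Given vector fields $Y_0,\dots,Y_m$, the *brackets of length one* are $Y_1,\dots,Y_m$. The brackets of length $l+1$ are the fields $[Y_j,Z]$ with $0\le j\le m$ and $Z$ of length $l$. Put
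$$
\gamma_\ell(z)=\min_{|\theta|=1}\ \sum_{Z\text{ of length}\le\ell}\langle Z(z),\theta\rangle^2 .
$$
*Hörmander's condition* holds at $z$ if $\gamma_\ell(z)>0$ for some $\ell$.

**Theorem 2.** *Assume (A1)–(A3), and Hörmander's condition for $(B+F,\sigma_1,\dots,\sigma_m)$ at $x_0$. Then all conclusions of Theorem 1 hold for (4). The upper bound is attained by the explicit scheme of Section 6.*

**Corollary 3.** *Assume (A1)–(A3) and let $U$ be any ball. For every small $\varepsilon>0$ there are $x,y\in U$ and $t\le T$ with $|x-y|\le\varepsilon$ and*
$$
\mathbb E|X_t^x-X_t^y|\ge e^{-C(\log\log(1/\varepsilon))^2}.
$$
*In particular, $x\mapsto X^x\in C([0,T];L^1(\mathbb P))$ is not Hölder continuous on any open set.*

Failure of Hölder continuity was previously shown for constructed examples [9, 16].

## 3. Preliminaries

Constants $C,c>0$ may change from line to line, also in exponents. They may depend on the equation, on $T,q,p$ and on the cutoff level $R$ introduced below. They never depend on $N$, on the parameters $\lambda,\Lambda,\eta,\rho,r,t,b$, or on a test function. For functions, $\|\cdot\|$ is the Lebesgue $L^2$ norm.

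Replacing $P$ by $P|B|^2$, we may assume that $|B|\ge c|P|$ on any fixed compact set. We use the standard sublevel bound for a nonzero polynomial:
$$
|\{H\le R,\ |P|<\eta\}|\le C\eta^c. \tag{5}
$$

Besides Hörmander's hypoellipticity theorem [11], we use two known facts.

**Fact A** (Kusuoka–Stroock [18, Theorem 2.17 and Corollary 3.25]; see [10] for an exposition of the method). *Let $Y_0,\dots,Y_m$ range over smooth fields supported in a fixed ball, with a fixed bound on each derivative. Fix $\ell$. There is $C$ such that, for $\eta,t\in(0,\frac12]$ and $\gamma_\ell(z)\ge\eta$, the diffusion generated by $Y_0+\frac12\sum_{k\ge1}Y_k^2$ has a transition density satisfying*
$$
p_t(z,z')+|\nabla_zp_t(z,z')|\le(\eta t)^{-C}\quad\text{for all }z'.
$$

**Fact B.** *Suppose that polynomial fields satisfy Hörmander's condition at every point of a compact semialgebraic set at which $P\ne0$. Then $\gamma_\ell\ge c|P|^C$ on that set, for some $\ell$.*

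Indeed, by Hilbert's basis theorem, finitely many brackets generate all the others over the polynomial ring. So one $\ell$ works at all these points. Łojasiewicz's inequality [3, Corollary 2.6.7] then applies to the continuous semialgebraic function $\gamma_\ell$.

Integration by parts gives, for real $f\in C_c^\infty$, the *energy inequality*
$$
\Big\langle\Big(Y_0+\tfrac12\sum_{k\ge1}Y_k^2\Big)f,f\Big\rangle\le-\tfrac14\sum_{k\ge1}\|Y_kf\|^2+C_0\|f\|^2 . \tag{6}
$$
The constant $C_0$ depends only on the suprema of the $|\operatorname{div}Y_k|$.

**Rescaling.** For $\lambda\ge1$ let $V^\lambda(x)=\delta_\lambda^{-1}V(\delta_\lambda x)$. Then $\xi=\delta_\lambda^{-1}X$ solves
$$
d\xi=(\lambda B+F^\lambda)(\xi)\,dt+\sum_k\sigma_k^\lambda(\xi)\circ dW^k. \tag{7}
$$
The polynomials $F^\lambda,\sigma_k^\lambda$ have bounded coefficients, and $\sigma_k^\lambda=\sigma_k^0+O(\lambda^{-c})$ coefficientwise.

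Fields of degree at most $0$ do not raise the weighted degree of a polynomial. Every polynomial of weighted degree at most that of $H$ is $O(1+H)$. Since $BH=0$, the Itô drift and diffusion coefficients of $\log(1+H(\xi_t))$ are bounded uniformly in $\lambda$. Hence there is no explosion, and for initial values in a bounded set,
$$
\mathbb P\Big(\sup_{t\le T}|\xi_t|\ge r\Big)\le Ce^{-c\log^2r},\qquad r\ge1. \tag{8}
$$
The same holds if $\lambda\geq 1$ is a deterministic Lipschitz function of time. The case $\lambda=1$ proves the moment assertion.

## 4. Separation of nearby solutions

Fix $R\ge1$ and a smooth $\chi$ with $\chi=1$ on $[0,3R]$ and $\chi=0$ on $[4R,\infty)$. The *cut-off equation* is (7) with all fields multiplied by $\chi(H)$. In this section $B,F^\lambda,\sigma_k^\lambda$ denote the cut-off fields. The field $B$ is still divergence free, so its flow $\Phi^s$ preserves both $H$ and Lebesgue measure.

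Write a pair of points as $x$ and $x+w$, and put
$$
\hat V(x,w)=\big(V(x),\,V(x+w)-V(x)\big).
$$
Two solutions driven by the same noise form a diffusion $Z$ on $\mathbb R^{2n}$ with generator
$$
L=\lambda\hat B+\hat F^\lambda+\tfrac12\sum_k(\hat\sigma_k^\lambda)^2 .
$$
Since $\operatorname{div}\hat V=\operatorname{div}V(x)+\operatorname{div}V(x+w)$, inequality (6) holds for $L$ with $C_0$ independent of $\lambda$.

Let $\Psi^s$ be the measure-preserving flow of $\hat B$, and write $\Psi=\Psi^1$. Put
$$
\Omega(\eta,\rho)=\{(x,w):H(x)\le R,\ |P(x)|\ge\eta,\ |w|\le\rho\}.
$$
Define $\Omega^+(\eta,\rho)$ in the same way, with $2R,\eta/2,2\rho$ in place of $R,\eta,\rho$.

The main estimate says that a function with small $Lf$ cannot concentrate near the diagonal $w=0$.

**Proposition 4.** *There is $\kappa\geq 1$ with the following property. Let $\Lambda$ be a sufficiently large integer, let $\lambda\ge\Lambda^\kappa$, and put $G=\Omega(\Lambda^{-1},\Lambda^{-\kappa})$. If $f\in C_c^\infty(\mathbb R^{2n})$ is real, $\|f\|=1$ and $\|Lf\|\le3\Lambda$, then $\int_Gf^2\le\frac12$.*

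Fix such an $f$. By (6), $\sum_k\|\hat\sigma_k^\lambda f\|^2\le C\Lambda$. Define
$$
a(r)^2=\iint_{r/4<|w|<4r}f^2\,dx\,dw,\qquad \mathcal A(w)=|w|^{-n/2}a(|w|).
$$
Then $\int_0^\infty a(r)^2\,dr/r=\log16$, so $\int\mathcal A^2\,dw\le C$.

### 4.1 Regularity near the diagonal

Call $(\eta,\rho)$ *admissible* if $0<\eta\le\frac12$ and $\rho+\lambda^{-1}\le\eta^{C_1}$. The constant $C_1\ge2$ is fixed in the next proof.

**Lemma 5.** *For every $t\in(0,\frac12]$ there is a function $g_t$, smooth on $\{w\ne0\}$, such that*
$$
\|(f-g_t)1_{|w|\le1}\|\le C\Lambda\sqrt t, \tag{9}
$$
*and, for every admissible $(\eta,\rho)$,*
$$
|g_t|+|\nabla_xg_t|+|w|\,|\nabla_wg_t|\le(\eta t)^{-C}\mathcal A(w)\quad\text{on }\Omega^+(\eta,\rho). \tag{10}
$$

*Proof.* We smooth $f$ using the auxiliary operator
$$
\mathcal L=\hat B+\lambda^{-1}\hat F^\lambda+\tfrac12\sum_k(\hat\sigma^\lambda_k)^2
=\lambda^{-1}L+\tfrac12(1-\lambda^{-1})\sum_k(\hat\sigma^\lambda_k)^2 .
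$$
Choose $\phi\in C_c^\infty(\{\frac12<|v|<2\})$ with $\sum_{r\in2^{\mathbb Z}}\phi(w/r)^2=1$ for $w\neq0$. Choose $\tilde\phi\in C_c^\infty(\mathbb R^n)$ equal to $1$ on $\{|v|\le3\}$.

For dyadic $r\le1$ put $\phi_r=\phi(w/r)$ and $f_r=\phi_rf$. Let $\mathcal L_r=Y_0+\frac12\sum Y_k^2$ be obtained from $\mathcal L$ by multiplying each field by $\tilde\phi(w/r)$. Set
$$
g_t=\sum_{r\le1}\phi_r\,e^{t\mathcal L_r}f_r .
$$

In the variables $(x,v)=(x,w/r)$, the field $\hat V$ becomes
$$
\Big(V(x),\ \int_0^1DV(x+srv)v\,ds\Big). \tag{11}
$$
So in these variables the $Y_k$ form a family as in Fact A, uniformly in $r$ and $\lambda$.

*Proof of (9).* The functions $Y_k\phi_r$ and $Y_k^2\phi_r$ are uniformly bounded. The Leibniz rule and the second formula for $\mathcal L$ therefore give
$$
\mathcal L_rf_r=\psi_0+\sum_{k\ge1}Y_k\psi_k,\qquad\sum_{k\ge0}\|\psi_k\|\le C\mathcal N_r,
$$
where
$$
\mathcal N_r^2=\iint_{r/2<|w|<2r}\Big(f^2+|Lf|^2+\sum_k|\hat\sigma_k^\lambda f|^2\Big).
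$$
The function $u=e^{t\mathcal L_r}f_r-f_r$ solves $\partial_tu=\mathcal L_ru+\mathcal L_rf_r$ with $u(0)=0$. By (6) and integration by parts,
$$
\begin{aligned}
\tfrac12\tfrac d{dt}\|u\|^2&\le-\tfrac14\sum_{k\geq1}\|Y_ku\|^2+C\|u\|^2+C\mathcal N_r\Big(\|u\|+\sum_{k\geq1}\|Y_ku\|\Big)\\
&\le C\|u\|^2+C\mathcal N_r^2 .
\end{aligned}
$$
Hence $\|u\|^2\le Ct\mathcal N_r^2$. On $\{0<|w|\le1\}$ we have $f=\sum_{r\le1}\phi_rf_r$. The supports of the $\phi_r$ have bounded overlap and $\sum_r\mathcal N_r^2\le C\Lambda^2$, so (9) follows.

*Proof of (10).* By (A2) and $B=[\mathcal E,B]$, the brackets of $(B,\sigma_1^0,\dots,\sigma^0_m)$ span $\mathfrak g$. The lift $V\mapsto(V(x),DV(x)v)$ preserves Lie brackets. By (A3) and Fact B, the lifted fields satisfy $\gamma_\ell\ge c|P(x)|^C$ on $\{H\le2R,\ \frac12\le|v|\le2\}$.

By (11), on this set the $Y_k$ differ from the lifted fields by $O(r+\lambda^{-c})$ in $C^\ell$. Only scales $r\le4\rho$ contribute to $g_t$ on $\Omega^+(\eta,\rho)$. If $C_1$ is large, the $Y_k$ therefore satisfy $\gamma_\ell\ge\eta^C$ at all the relevant points.

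At these points, Fact A bounds $e^{t\mathcal L_r}f_r$ and its $(x,v)$-gradient by
$$
(\eta t)^{-C}\|f_r\|_{L^2(dx\,dv)}=(\eta t)^{-C}r^{-n/2}\|f_r\|.
$$
Where $\phi_r\ne0$ we have $r\asymp|w|$ and $\|f_r\|\le a(|w|)$. This proves (10). ∎

### 4.2 Almost invariance under the deterministic flow

**Lemma 6.** *Let $(\eta,\rho)$ be admissible, $\Omega=\Omega(\eta,\rho)$ and $t\in(0,\frac12]$. Then*
$$
\int_{\Omega\cap\Psi^{-1}\Omega}(f\circ\Psi-f)^2\le\Lambda\lambda^{-1}(\eta t)^{-C}+C\Lambda\sqrt t .
$$

*Proof.* Let $\varphi$ have bounded support and be smooth off $\{w=0\}$. Put
$$
\|\varphi\|_*=\|\varphi\|+\|\nabla_x\varphi\|+\big\||w|\nabla_w\varphi\big\|.
$$
Each of our fields satisfies $\|\hat V\varphi\|\le C\|\varphi\|_*$. Integrating by parts in $\lambda\hat Bf=Lf-\hat F^\lambda f-\frac12\sum(\hat\sigma_k^\lambda)^2f$ gives
$$
|\langle\hat Bf,\varphi\rangle|\le C\Lambda\lambda^{-1}\|\varphi\|_* .
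$$
There is no boundary term at $w=0$, because cutting off at $|w|\asymp\epsilon$ is bounded for $\|\cdot\|_*$ uniformly in $\epsilon$.

For $|s|\le1$, the second component $w'=\Phi^s(x+w)-\Phi^s(x)$ of $\Psi^s$ satisfies $|w'|\asymp|w|$, $|\partial_xw'|\le C|w|$ and $|\partial_ww'|\le C$. Thus $\|\varphi\circ\Psi^s\|_*\le C\|\varphi\|_*$, and
$$
|\langle f\circ\Psi-f,\varphi\rangle|=\Big|\int_0^1\langle\hat Bf,\varphi\circ\Psi^{-s}\rangle\,ds\Big|\le C\Lambda\lambda^{-1}\|\varphi\|_* . \tag{12}
$$

Choose a smooth $\zeta_0$ with $1_\Omega\le\zeta_0\le1_{\Omega^+(\eta,\rho)}$ and $|\nabla_x\zeta_0|+|w||\nabla_w\zeta_0|\le C/\eta$. Put
$$
\zeta=\zeta_0\cdot(\zeta_0\circ\Psi),\qquad \varphi=\zeta\cdot(g_t\circ\Psi-g_t).
$$
By (10), $\|\varphi\|_*\le(\eta t)^{-C}$. By (9), $\|\varphi-\zeta\cdot(f\circ\Psi-f)\|\le C\Lambda\sqrt t$. Inserting $\varphi$ in (12) bounds $\int\zeta\,(f\circ\Psi-f)^2$ as required. ∎

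### 4.3 Stretching reduces overlap

**Lemma 7.** *Let $A$ be a matrix with $\det A=1$. Let $\theta$ be a measurable map on $O\subset\mathbb R^n$ with $\frac12|Aw|\le|\theta(w)|\le2|Aw|$. Then*
$$
\int_O\mathcal A(w)\mathcal A(\theta(w))\,dw\le C\|A\|^{-1/4}.
$$

*Proof.* Define $a_*$ like $a$, with $8$ in place of $4$. Then $\mathcal A(\theta(w))\le C|Aw|^{-n/2}a_*(|Aw|)$. By polar coordinates and Cauchy–Schwarz, the integral is at most
$$
C\int_{S^{n-1}}|Av|^{-n/2}\int_0^\infty a(r)\,a_*(r|Av|)\,\frac{dr}r\,dv\le C\int_{S^{n-1}}|Av|^{-n/2}\,dv .
$$
The set $\{|Av|>\|A\|^{1/2}\}$ contributes at most $C\|A\|^{-n/4}$.

Its complement has measure at most $C\|A\|^{-1/2}$, because $|Av|\ge\|A\|\,|\langle v,e\rangle|$ for some unit vector $e$. Since $\det A=1$, we have $\int_{S^{n-1}}|Av|^{-n}dv=|S^{n-1}|$. By Cauchy–Schwarz, the complement contributes at most $C\|A\|^{-1/4}$. ∎

### 4.4 Proof of Proposition 4

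Let $b$ be a large fixed integer, and set
$$
\eta_1=\Lambda^{-b},\quad J=\Lambda^{b^2},\quad\eta_2=\Lambda^{-b^3},\quad M=\Lambda^{b^4},\quad\kappa=b^5,
$$
$$
\rho=M^{-1},\quad t_1=\Lambda^{-4},\quad t_2=(\Lambda J)^{-4},\quad g=g_{t_1},\quad g'=g_{t_2}.
$$
For large $b$, the pair $(\eta,\rho)$ is admissible for every $\eta\in[\eta_2,\frac12]$. Below, $o(1)$ refers to $\Lambda\to\infty$ and is uniform in $f$ and $\lambda$. By (9),
$$
\|g1_{|w|\leq 1}\|\le2,\qquad \int_Gf^2=\int_Gfg+o(1).
$$

**Step 1: remove exceptional orbits.** Let $\mathcal X$ be the set of $x\in\{H\le R\}$ for which
$$
|P(\Phi^Jx)|<\eta_1\quad\text{or}\quad\min_{i=0,\dots,J}|P(\Phi^ix)|<\eta_2 .
$$
By (5) and invariance of measure, $|\mathcal X|\le C\eta_1^c+CJ\eta_2^c\le C\Lambda^{-cb}$.

Let $G'=\{(x,w)\in G:x\notin\mathcal X\}$. By (10) with $\eta=\Lambda^{-1}$, we have $|g|\le\Lambda^C\mathcal A$ on $G$. Hence $\|g1_{G\setminus G'}\|\le\Lambda^{C-cb}$. For large $b$, this gives
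$$
\int_Gf^2=\int_{G'}fg+o(1). \tag{13}
$$

**Step 2: stop each orbit after it has stretched.** For $x\in\{H\le R\}\setminus\mathcal X$ write $A_i=D\Phi^i(x)$. Let $j=j(x)$ be the first integer $i\le J$ with $\|A_i\|\ge M$, or $j=J$ if there is none. For $i\le j$ we have $\det A_i=1$, $\|A_i\|\le CM$ and $\|A_i^{-1}\|\le CM^{n-1}$.

Homogeneity gives $\Phi^s(\delta_\vartheta x)=\delta_\vartheta\Phi^{\vartheta s}(x)$ for $\vartheta$ near $1$. Differentiating at $\vartheta=1$ yields the shear identity
$$
D\Phi^s(x)\,\mathcal E(x)=\mathcal E(\Phi^sx)+sB(\Phi^sx).
$$
Therefore $\|A_J\|\ge cJ\eta_1-C\ge J^{1/2}$. In summary,
$$
\|A_j\|\ge J^{1/2}\ \text{ if }j=J,\qquad\|A_j\|\ge M\ \text{ if }j<J. \tag{14}
$$

Next we check that linearization is accurate up to time $j$. Let $|w|\le\Lambda^{-\kappa}=M^{-b}$, and put $w_i=\Phi^i(x+w)-\Phi^i(x)$ and $u_i=A_i^{-1}w_i$. Taylor's formula gives $w_{i+1}=D\Phi^1(\Phi^ix)w_i+O(|w_i|^2)$. So for $i<j$,
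$$
|u_{i+1}-u_i|\le CM^{n+1}|u_i|^2 .
$$
If $b\ge2n+3$, induction gives $|u_i-w|\le CJM^{n+1}|w|^2$ for $i\le j$. Consequently
$$
|w_i-A_iw|\le CJM^{2n+1}|w|\,|A_iw|\le\tfrac12|A_iw|. \tag{15}
$$
In particular $|w_i|\le\rho$. So for $z=(x,w)\in G'$, all points $\Psi^iz$ with $i\le j(x)$ lie in $\Omega:=\Omega(\eta_2,\rho)$.

**Step 3: transport $f$ along the orbit.** Put $\Theta(z)=\Psi^{j(x)}(z)$ on $G'$. Telescoping gives
$$
|f\circ\Theta-f|\,1_{G'}\le\sum_{i<J}\big(|f\circ\Psi-f|\,1_{\Omega\cap\Psi^{-1}\Omega}\big)\circ\Psi^i .
$$
By Lemma 6 with $t=t_2$,
$$
\|(f\circ\Theta-f)1_{G'}\|^2\le\Lambda^{Cb^3-b^5}+CJ^2\Lambda\sqrt{t_2}=o(1).
$$

Split $G'$ into $G_1=\{j=J\}$ and $G_2=\{j<J\}$. On $G_1$ the map $\Theta=\Psi^J$ preserves measure, so (9) gives $\|((f-g)\circ\Theta)1_{G_1}\|=o(1)$. On $G_2$, summing over the values of $j$ gives
$$
\|((f-g')\circ\Theta)1_{G_2}\|^2\le CJ\Lambda^2t_2=o(1).
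$$
Together with (13), these estimates show that
$$
\int_Gf^2=\int_{G_1}g\cdot(g\circ\Theta)+\int_{G_2}g\cdot(g'\circ\Theta)+o(1).
$$

**Step 4: bound the overlaps.** On $G_1$, both $z$ and $\Theta z$ lie in $\Omega(\eta_1,\rho)$. On $G_2$, both lie in $\Omega(\eta_2,\rho)$. Apply (10), and then apply Lemma 7 for each fixed $x$, using (14) and (15). This gives
$$
\Big|\int_{G_1}g\cdot(g\circ\Theta)\Big|\le\Lambda^{Cb}J^{-1/8},\qquad\Big|\int_{G_2}g\cdot(g'\circ\Theta)\Big|\le\Lambda^{Cb^3}M^{-1/4}.
$$
Both bounds tend to zero if $b$ is large. Hence $\int_Gf^2=o(1)$. ∎

### 4.5 The probabilistic form

Let $\mathcal D=\{H(x)\le4R,\ H(x+w)\le4R\}$. This compact set is invariant for $Z$.

**Proposition 8.** *Fix $\tau\in(0,T]$, and let $\Lambda,\lambda,G$ be as in Proposition 4. For large $\Lambda$ and every nonnegative $p_0\in L^2$ supported in $\mathcal D$,*
$$
\int p_0(z)\,\mathbb P_z\Big(\int_0^\tau1_{G^c}(Z_t)\,dt\le\frac\tau8\Big)dz\le C\|p_0\|\,e^{-\Lambda\tau/8}.
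$$

*Proof.* The semigroup of $Z$ preserves $C_c^\infty$. By (6) it extends to a strongly continuous semigroup on $L^2$ of norm at most $e^{C_0t}$, and $C_c^\infty$ is a core. Put
$$
\mathcal K=C_0+1+\Lambda1_{G^c}-L .
$$
This operator is invertible and has the same core.

Let $f\in C_c^\infty$ with $\|f\|=1$ and $\|\mathcal Kf\|\le\Lambda$. Then $\|Lf\|\le3\Lambda$, so (6) and Proposition 4 give
$$
\|\mathcal Kf\|\ge\langle\mathcal Kf,f\rangle\ge\Lambda\int_{G^c}f^2\ge\Lambda/2 .
$$
It follows that $\|\mathcal K^{-1}\|\le2/\Lambda$.

Put $I(t)=\int p_0(z)\,\mathbb E_z\exp\big(-\Lambda\int_0^t1_{G^c}(Z_s)ds\big)\,dz$. By the Feynman–Kac formula,
$$
I(t)=e^{(C_0+1)t}\langle p_0,e^{-t\mathcal K}1_{\mathcal D}\rangle .
$$
Expanding $e^{\Lambda t/4}$ in its power series and using monotone convergence, we get
$$
\int_0^\infty e^{(\Lambda/4-C_0-1)t}I(t)\,dt=\sum_{i\ge0}(\Lambda/4)^i\langle p_0,\mathcal K^{-i-1}1_{\mathcal D}\rangle\le\frac{C\|p_0\|}\Lambda .
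$$
Since $I$ is nonincreasing, $I(\tau)\le C\|p_0\|e^{-\Lambda\tau/4}$. Markov's inequality finishes the proof. ∎

## 5. The lower bound

Set
$$
h=N^{-2},\qquad\Lambda=\lceil\log^2N\rceil,\qquad\lambda=\Lambda^{\kappa'},
$$
where $\kappa'\ge\kappa$ is a sufficiently large constant, chosen after $R$.

To *resample* $W$ on an interval means to redraw its increments there, conditionally independently, given its iterated integrals of order at most $q$ over that interval. All other increments are kept. The result $W'$ is a Brownian motion. By Chen's identity [5], $\mathbf S'_t=\mathbf S_t$ for every $t$ outside the interior of the interval.

### 5.1 Resampling creates a perturbation of polynomial size

**Lemma 9.** *Let $H(x)\le R$ and $|P(x)|\ge1/\Lambda$. Let $\xi,\xi'$ solve the cut-off equation from $x$, driven by $W$ and by its resampling on $[0,h]$. There is an event of probability $1-o(1)$, uniformly in $x$, such that the law of $(\xi_h,\xi_h')$ restricted to this event has a density bounded by $N^C$.*

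*Proof.* Let $\mathbb G$ be the free nilpotent Lie group of step $q$ with generators $e_0,\dots,e_m$. The iterated integrals of $(\lambda t,W_t)$ form a process $\Gamma$ in $\mathbb G$ with
$$
d\Gamma=\Gamma\Big(\lambda e_0\,dt+\sum_ke_k\circ dW^k\Big).
$$
Let $\mathbb G_0$ be the subgroup whose Lie algebra is the ideal generated by $e_1,\dots,e_m$. Identify it with Euclidean space by exponential coordinates.

The process $\Sigma_t=e^{-\lambda te_0}\Gamma_t$ lies in $\mathbb G_0$, and $\Sigma_h$ generates the same $\sigma$-field as $\mathbf S_h$. It is a diffusion with drift $\lambda U_0$ and noise fields $U_k$, where
$$
U_0(\Sigma)=\Sigma e_0-e_0\Sigma,\qquad U_k(\Sigma)=\Sigma e_k .
$$
These fields are polynomial. Right-invariant and left-invariant fields commute, so the brackets of $(U_0,\dots,U_m)$ are the left-invariant fields of the corresponding brackets of $(e_0,\dots,e_m)$. They span the tangent space of $\mathbb G_0$, and those of length greater than $q$ vanish. In particular, $\Sigma_h$ has a density $\varrho$.

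We claim that the joint fields $(U_0,B)$ and $(U_k,\sigma_k^0)$ satisfy Hörmander's condition wherever $P(x)\ne0$. It suffices to show that the brackets of $(B,\sigma^0_1,\dots,\sigma_m^0)$ of length greater than $q$ span $\mathbb R^n$ at $x$.

Apply (A3) with $v=B(x)\ne0$. The vectors $[B,V](x)=DV(x)B(x)$, with $V\in\mathfrak g$ and $V(x)=0$, fill $\mathbb R^n$. Since $B=(\operatorname{ad}\mathcal E)^qB$, each $[B,V]$ is a combination of brackets of length greater than $q$. This proves the claim.

After a time change by the factor $\lambda$, the process $(\Sigma,\xi)$ has fields
$$
(U_0,\ B+\lambda^{-1}F^\lambda),\qquad\lambda^{-1/2}(U_k,\ \sigma_k^\lambda).
$$
By Fact B, if $\kappa'$ is large, these satisfy at the starting point
$$
\gamma_\ell\ge\lambda^{-\ell}\big(c\Lambda^{-C}-C\lambda^{-c}\big)\ge\lambda^{-C}.
$$

Let $\mathsf A$ be the event that $\Sigma$ stays in the unit ball up to time $h$. Since $\lambda h\to0$, we have $\mathbb P(\mathsf A)\to1$. Cut off the $U_k$ outside that ball and apply Fact A at time $\lambda h$. It shows that the law of $(\Sigma_h,\xi_h)$ restricted to $\mathsf A$ has density at most $N^C$.

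So, given $\Sigma_h=s$ with $\varrho(s)\ge h$, the conditional law of $\xi_h$ restricted to $\mathsf A$ has density at most $N^C/h$. Moreover $\mathbb P(\mathsf A,\ \varrho(\Sigma_h)<h)\le Ch$.

Let $\mathsf A'$ be the analogous event for $W'$. By conditional independence, $\mathsf A\cap\mathsf A'\cap\{\varrho(\Sigma_h)\ge h\}$ is the required event. ∎

### 5.2 Amplification of the perturbation

Hörmander's condition holds in a ball around $x_0$. By Hörmander's theorem, the solution killed on leaving that ball has a density that is jointly continuous in positive time and space. This density is not identically zero for small times. Hence there are a ball $U$ and constants $c_0,t_0,\tau>0$, with $t_0+\tau<T/2$, such that
$$
\mathbb P(X_t\in\cdot)\ge c_0\operatorname{Unif}(U)\qquad\text{for all }t\in[t_0,t_0+\tau]. \tag{16}
$$

Put $s_0=T-t_0-\tau-h$, so that $s_0\ge T/4$ for large $N$. Consider the following auxiliary experiment. Start (4) from $\operatorname{Unif}(U)$. Let $X'$ have the same initial value and be driven by the resampling of $W$ on $[s_0,s_0+h]$. Define
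$$
\pi(u)=\mathbb P\big(|X_{s_0+h+u}-X'_{s_0+h+u}|\ge2\big).
$$

**Lemma 10.** *For large $N$, $\ \frac1\tau\int_0^\tau\pi(u)\,du\ge e^{-C(\log\log N)^2}$.*

*Proof.* By (A2), $\mathcal E=\sum_k\theta_k\sigma_k$ for some $\theta\in\mathbb R^m$. Put $\beta=s_0^{-1}\log\lambda$. Let $\mathbb Q$ be the Girsanov measure under which $W_t-\beta\theta\,(t\wedge s_0)$ is a Brownian motion. Then
$$
\mathbb E\big[(d\mathbb Q/d\mathbb P)^2\big]=e^{|\theta|^2\beta^2s_0}\le e^{C\log^2\lambda}. \tag{17}
$$
Under $\mathbb Q$, the equation acquires the drift $\beta\mathcal E$ on $[0,s_0]$. The resampling is unaffected.

Put $\lambda(t)=e^{\beta(t\wedge s_0)}$, $\xi_t=\delta_{\lambda(t)}^{-1}X_t$ and $\xi'_t=\delta_{\lambda(t)}^{-1}X'_t$. Differentiating the dilation cancels the new drift exactly. So under $\mathbb Q$ both processes solve (7) with parameter $\lambda(t)$, and $\lambda(t)=\lambda$ for $t\ge s_0$.

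By (8), we can choose $R$ independent of $N$ and $\kappa'$ such that $U\subset\{H\le R\}$ and
$$
\mathbb Q\Big(\sup_{t\le T}H(\xi_t)\ge R\Big)\le0.01 .
$$
The same bound holds for $\xi'$. Let $\bar\xi,\bar\xi'$ be the corresponding solutions of the cut-off equation, and put $Z=(\bar\xi,\bar\xi'-\bar\xi)$.

Apply (6) to the backward Kolmogorov equation of $\bar\xi$. It shows that the evolution operators are bounded on $L^2$, uniformly in $N$ and $t\le T$. By duality, $\bar\xi_t$ has a density of bounded $L^2$ norm. By (5), uniformly in $t\le T$,
$$
\mathbb Q\big(H(\bar\xi_t)\le R,\ |P(\bar\xi_t)|<1/\Lambda\big)=o(1). \tag{18}
$$

Now apply Lemma 9 at time $s_0$. The law of $Z_{s_0+h}$ dominates a measure of mass $0.99-o(1)$ that is supported in $\mathcal D$ and has density at most $N^C$. Since $N^Ce^{-\Lambda\tau/8}\to0$, Proposition 8 gives
$$
\frac1\tau\int_0^\tau\mathbb Q(Z_{s_0+h+u}\notin G)\,du\ge\frac{0.99}8-o(1).
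$$
Discard the event that $\xi$ or $\xi'$ reaches $\{H\ge R\}$, which has probability at most $0.02$. Discard also the event in (18). For large $N$, we obtain
$$
\frac1\tau\int_0^\tau\mathbb Q\big(|\xi_{s_0+h+u}-\xi'_{s_0+h+u}|>\Lambda^{-\kappa}\big)\,du\ge0.1 .
$$

If $\kappa'$ is large, $|w|>\Lambda^{-\kappa}$ implies $|\delta_\lambda w|\ge2$. Cauchy–Schwarz on the product of $[0,\tau]$ and the probability space, together with (17), gives
$$
\frac1\tau\int_0^\tau\pi(u)\,du\ge0.01\,e^{-C\log^2\lambda}.
$$
Finally, $\log\lambda\le C\log\log N$. ∎

### 5.3 Proof of (2)

Return to the initial value $x_0$, and fix an algorithm of cost $N$. For $u\in[0,\tau]$, resample $W$ on $I_u=(T-u-h,\,T-u)$ and call the resulting solution $X^{(u)}$.

The interval $I_u$ begins exactly $s_0$ after the time $t_0+\tau-u$. The Markov property at that time and (16) give
$$
\mathbb P\big(|X_T-X_T^{(u)}|\ge2\big)\ge c_0\pi(u).
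$$

Let $\mathsf B_u$ be the event that the algorithm, run on $W$, makes an evaluation in $I_u$. Each evaluation time lies in $I_u$ for a set of $u$ of measure at most $h$. Hence $\int_0^\tau\mathbb P(\mathsf B_u)\,du\le Nh$.

Run the algorithm with the same seed on the resampled path. Off $\mathsf B_u$ it receives the same answers, so it returns the same output. If moreover $|X_T-X_T^{(u)}|\ge2$, one of the two runs has error at least $1$. The two runs have the same law, so
$$
2\,\mathbb P\big(|X_T-\widehat X|\ge1\big)\ge c_0\pi(u)-\mathbb P(\mathsf B_u).
$$
Averaging over $u$ and using Lemma 10 gives
$$
2\,\mathbb P\big(|X_T-\widehat X|\ge1\big)\ge c_0e^{-C(\log\log N)^2}-\frac1{\tau N}.
$$
This proves (2), and with it the lower bound in (3). ∎

**Proof of Corollary 3.** Repeat the proof of Lemma 10 with $N=\lceil1/\varepsilon\rceil$, with $s_0=\tau=T/2$, and with no resampling interval. Start the pair from the uniform law on $\{(x,y)\in U^2:|x-y|\le\varepsilon\}$.

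The marginals have uniformly bounded densities, so (18) still holds. Inequality (6) for the two-point motion bounds the $L^2$ norm of the density of $Z_{s_0}$ by $N^C$. This replaces Lemma 9.

We conclude that the average of $\mathbb P(|X_t^x-X_t^y|\ge2)$ over the initial pair and over $t\in[T/2,T]$ is at least $e^{-C(\log\log N)^2}$. ∎

## 6. The upper bound

Let $\mu$ be the Itô drift of (4), and put $\Delta=T/N$. The tamed Milstein method of [21] is $Y_0=x_0$ and
$$
Y_{j+1}=Y_j+\frac{\Delta\,\mu(Y_j)}{1+\Delta|\mu(Y_j)|}+\sum_k\sigma_k(Y_j)\big(W^k_{(j+1)\Delta}-W^k_{j\Delta}\big)+\sum_{k,l}(D\sigma_l\,\sigma_k)(Y_j)\,I_j^{kl},
$$
where the $I_j^{kl}$ are the iterated Itô integrals over the step. For commutative noise, including diagonal noise, only Brownian increments are needed. If $q=1$ and the noise is not commutative, omit the last sum; the proof is unchanged.

Let $\Pi_r$ be the projection onto the ball of radius $r=(\log N)^\epsilon$, with $\epsilon>0$ small and fixed. The output is $\widehat X=\Pi_rY_N$. We may assume $p\ge2$.

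Compose each coefficient of the Itô equation and of the scheme with $\Pi_r$. Call the resulting processes $X^r$ and $Y^r$. Their coefficients are bounded and Lipschitz with a constant $K_r\le Cr^C\le(\log N)^{1/4}$.

Each step of $Y^r$ differs from an Euler step by a drift term of size at most $K_r^2\Delta^2$ and a martingale difference of $L^p$ norm at most $CK_r\Delta$. The usual Burkholder–Davis–Gundy and Gronwall estimate, applied to squared $L^p$ norms, gives
$$
\Big\|\max_j|X^r_{j\Delta}-Y_j^r|\Big\|_{L^p}\le Ce^{CK_r^2}N^{-1/2}\le N^{-1/3}
$$
for large $N$.

Let $\mathsf G$ be the event that $\sup_{t\le T}|X_t|\le r-1$ and that the maximum above is at most $1$. On $\mathsf G$ we have $X=X^r$, $Y=Y^r$ and $\widehat X=Y_N$. By (8),
$$
\mathbb P(\mathsf G^c)\le Ce^{-c\log^2r}+N^{-1/3}.
$$
Therefore
$$
\|X_T-\widehat X\|_{L^p}\le N^{-1/3}+\big(\|X_T\|_{L^{2p}}+r\big)\,\mathbb P(\mathsf G^c)^{1/(2p)}\le e^{-c(\log\log N)^2}.
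$$
This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

Let $\mathfrak h_x=\{DV(x):V\in\mathfrak g,\ V(x)=0\}$. This is a Lie algebra of matrices. Condition (A3) holds at $x$ if $\mathfrak g$ spans $\mathbb R^n$ at $x$ and $\mathfrak h_xv=\mathbb R^n$ for every $v\ne0$.

### 7.1 A criterion for diagonal noise

Diagonal noise always satisfies (A2). Suppose that each $B_i$ is independent of $x_i$, so that $\operatorname{div}B=0$. Draw an edge $j\to i$ if $B_i$ depends on $x_j$. To a monomial $x^{\mathbf a}\partial_i$ of $B$, attach the *exponent vector* $\omega=\mathbf a-e_i$.

**Lemma 11.** *With diagonal noise, (A3) holds with $P=\prod_ix_i$ if this graph is strongly connected and the exponent vectors span $\mathbb R^n$. If $B$ is quadratic and $x\cdot B(x)=0$, strong connectivity alone suffices.*

*Proof.* We have $[x_j\partial_j,x^{\mathbf a}\partial_i]=\omega_j\,x^{\mathbf a}\partial_i$. Distinct monomials of $B$ have distinct exponent vectors, because $i$ is the position of the only negative entry of $\omega$. Hence $\mathfrak g$ contains each monomial of $B$ separately.

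Fix $\bar x$ with nonzero coordinates. The fields $x_i\partial_i$ span $\mathbb R^n$ there. The field $((x/\bar x)^\omega-1)\,x_i\partial_i$ lies in $\mathfrak g$ and vanishes at $\bar x$. In the basis $(\bar x_je_j)_j$, its derivative is the matrix
$$
v\mapsto(\omega\cdot v)\,e_i .
$$

Fix $v\ne0$. Let $I$ be the set of $i$ such that some monomial of $B_i$ has $\omega\cdot v\ne0$. It is nonempty because the exponent vectors span $\mathbb R^n$.

Given any index $i$, choose a shortest path $i_0\to\dots\to i_s=i$ starting in $I$. Let $M_0$ be the matrix of a monomial of $B_{i_0}$ with $M_0v\ne0$. For $l\ge1$, let $M_l$ be the matrix of a monomial of $B_{i_l}$ containing $x_{i_{l-1}}$. For $l\ge1$ we have $i_l\notin I$, so $M_lv=0$. Therefore
$$
[M_s,[\dots,[M_1,M_0]\dots]]\,v=M_s\cdots M_0v ,
$$
and this is a nonzero multiple of $e_i$. Thus $\mathfrak h_{\bar x}v=\mathbb R^n$.

For the last assertion, let $v$ be orthogonal to all exponent vectors. If $x_jx_l$ occurs in $B_i$, then $v_i=v_j+v_l$. The term $x_ix_jx_l$ must cancel in $x\cdot B(x)$. So $x_ix_l$ occurs in $B_j$, or $x_ix_j$ occurs in $B_l$. This forces $v_l=0$ or $v_j=0$.

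Hence some coordinate of $v$ vanishes, and $v_i=0$ implies $v_j=v_l=0$. Strong connectivity gives $v=0$. ∎

### 7.2 The finite-dimensional models

**(a) Lorenz.** Take weights $(1,2,2)$ and
$$
B=(\alpha_1y,\,-xz,\,xy),\qquad H=y^2+z^2+(x^2-2\alpha_1z)^2 .
$$
Then (A1) holds. The graph is strongly connected, and the exponent vectors $(-1,1,0)$, $(1,-1,1)$, $(1,1,-1)$ are independent. Lemma 11 gives (A3).

Separating monomials as in Lemma 11, the span of the brackets of the full equation contains $x\partial_x$, $y\partial_y$, $y\partial_x$, $x\partial_y$ and $xy\partial_z$. It therefore also contains
$$
[y\partial_x,xy\partial_z]=y^2\partial_z,\qquad[x\partial_y,xy\partial_z]=x^2\partial_z .
$$
So Hörmander's condition holds off the $z$-axis.

In (b) and (c), take all weights equal to $1$ and $H=|x|^2$. The noise is nondegenerate at $x_0$, so Hörmander's condition holds there.

**(b) Lorenz 96.** The drift is $(x_{i+1}-x_{i-2})x_{i-1}-x_i+\text{const}$, with cyclic indices. Its quadratic part conserves $|x|^2$. For $n\ge4$, $B_i$ does not depend on $x_i$, and the edges $i-1\to i$ make the graph strongly connected.

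**(c) Galerkin Navier–Stokes.** Use the real and imaginary parts of the vorticity coefficients $\zeta_k=\overline{\zeta_{-k}}$ as coordinates. Up to a sign convention, the nonlinearity is
$$
B_k=\tfrac12\sum_{l+l'=k}(l\times l')\big(|l|^{-2}-|l'|^{-2}\big)\zeta_l\zeta_{l'} .
$$
It conserves the enstrophy $\sum|\zeta_k|^2$. Parallel modes do not interact, so $B_k$ does not involve $\zeta_{\pm k}$.

If three modes form a nondegenerate triangle with distinct side lengths, their six real coordinates lie in one strongly connected component. The following triangles connect all modes.

* If $|k_2|\ge2$, use $\{e_1,k,k\pm e_1\}$, with the sign chosen to stay within the truncation.
* If $|k_1|\ge2$, use $\{e_2,k,k\pm e_2\}$. The mode $(2,2)$ then connects $e_1$ to $e_2$.
* For the remaining modes $(1,\pm1)$, use $\{e_1,(1,\pm1),(2,\pm1)\}$.

So Lemma 11 applies in (b) and (c).

Adding constant noise fields preserves (A1)–(A3). If they span $\mathbb R^n$, Hörmander's condition holds everywhere. This proves the remark on additive noise after Theorem 1.

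### 7.3 The untruncated Navier–Stokes equations

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider
$$
du=(\nu\Delta u-u\cdot\nabla u-\nabla p)\,dt+\sum_{k=1}^9G_ku\,dW^k,\qquad\operatorname{div}u=0 .
$$
Let $\mathcal V$ be the three-dimensional space of velocity fields
$$
u(y_1,y_2)=\big(x_1,\ x_2\cos y_1+x_3\sin y_1\big),\qquad x\in\mathbb R^3 .
$$
Let the $G_k$ be the nine matrix units on $\mathcal V$, extended by zero on $\mathcal V^\perp$. Take any $u_0\in\mathcal V\setminus\{0\}$.

Both $\Delta u$ and $u\cdot\nabla u$ lie in $\mathcal V$ when $u$ does. By pathwise uniqueness, the solution stays in $\mathcal V$. There it solves (4) with
$$
B=(0,\,-x_1x_3,\,x_1x_2),\qquad H=|x|^2,
$$
and with noise fields spanning all linear vector fields. Conditions (A1) and (A2) hold, and the noise is nondegenerate at $u_0$.

For (A3), take $P=|B|^2$ and suppose $B(x)\ne0$. The algebra $\mathfrak h_x$ contains every matrix $A$ with $Ax=0$. This settles all $v$ not parallel to $x$.

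For $v=x$, choose a matrix $A_0$ with $A_0x=B(x)$. Then $A_1=DB(x)-A_0$ lies in $\mathfrak h_x$, and $A_1x=B(x)$ is orthogonal to $x$. As $A$ ranges over the matrices with $Ax=0$, the vectors $[A,A_1]x=AB(x)$ fill $\mathbb R^3$.

So Theorem 2 applies on $\mathcal V$. Orthogonal projection onto $\mathcal V$ does not increase the error of an $L^2$-valued approximation, and (d) follows. ∎

## 8. Scope

The bounds (3) match up to the constant in the exponent, which we have not determined. They are asymptotic and are caused by rare excursions, so they are consistent with polynomial rates in probability.

Example (d) uses a mean flow. For the zero-mean Navier–Stokes equations considered in [2], we have treated the Galerkin truncations in (c) but not the untruncated equation.

## References

1. J. Bedrossian, A. Blumenthal, S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, *Invent. Math.* 227 (2022).
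2. H. Bessaih, A. Millet, Strong $L^2$ convergence of time numerical schemes for the stochastic 2D Navier–Stokes equations, *IMA J. Numer. Anal.* 39 (2019).
3. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
4. D. Chemnitz, M. Engel, M. Scheutzow, Stochastic flows with strong shear, Part I: strong completeness and set attractors, arXiv:2610.06321.
5. K.-T. Chen, Integration of paths, geometric invariants and a generalized Baker–Hausdorff formula, *Ann. of Math.* 65 (1957).
6. P. Constantin, A. Kiselev, L. Ryzhik, A. Zlatoš, Diffusion and mixing in fluid flow, *Ann. of Math.* 168 (2008).
7. H. Furstenberg, Noncommuting random products, *Trans. Amer. Math. Soc.* 108 (1963).
8. M. Gerencsér, A. Jentzen, D. Salimova, On stochastic differential equations with arbitrarily slow convergence rates for strong approximation in two space dimensions, *Proc. R. Soc. A* 473 (2017).
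9. M. Hairer, M. Hutzenthaler, A. Jentzen, Loss of regularity for Kolmogorov equations, *Ann. Probab.* 43 (2015).
10. M. Hairer, On Malliavin's proof of Hörmander's theorem, *Bull. Sci. Math.* 135 (2011).
11. L. Hörmander, Hypoelliptic second order differential equations, *Acta Math.* 119 (1967).
12. M. Hutzenthaler, A. Jentzen, P. E. Kloeden, Strong convergence of an explicit numerical method for SDEs with nonglobally Lipschitz continuous coefficients, *Ann. Appl. Probab.* 22 (2012).
13. M. Hutzenthaler, A. Jentzen, Numerical approximations of stochastic differential equations with non-globally Lipschitz continuous coefficients, *Mem. Amer. Math. Soc.* 236 (2015); arXiv:1203.5809.
14. M. Hutzenthaler, A. Jentzen, On a perturbation theory and on strong convergence rates for stochastic ordinary and partial differential equations with non-globally monotone coefficients, *Ann. Probab.* 48 (2020); arXiv:1401.0295.
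15. A. Jentzen, T. Müller-Gronbach, L. Yaroslavtseva, On stochastic differential equations with arbitrary slow convergence rates for strong approximation, *Commun. Math. Sci.* 14 (2016).
16. A. Jentzen, B. Kuckuck, T. Müller-Gronbach, L. Yaroslavtseva, Counterexamples to local Lipschitz and local Hölder continuity with respect to the initial values for additive noise driven SDEs with smooth drift coefficient functions with at most polynomially growing derivatives, arXiv:2001.03472.
17. C. Kumar, S. Sabanis, On Milstein approximations with varying coefficients: the case of super-linear diffusion coefficients, *BIT* 59 (2019).
18. S. Kusuoka, D. Stroock, Applications of the Malliavin calculus, Part II, *J. Fac. Sci. Univ. Tokyo Sect. IA Math.* 32 (1985).
19. T. Müller-Gronbach, L. Yaroslavtseva, A note on strong approximation of SDEs with smooth coefficients that have at most linearly growing derivatives, *J. Math. Anal. Appl.* 467 (2018); arXiv:1707.08818.
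20. M. V. Tretyakov, Z. Zhang, A fundamental mean-square convergence theorem for SDEs with locally Lipschitz coefficients and its applications, *SIAM J. Numer. Anal.* 51 (2013).
21. X. Wang, S. Gan, The tamed Milstein method for commutative stochastic differential equations with non-globally Lipschitz continuous coefficients, *J. Difference Equ. Appl.* 19 (2013); arXiv:1102.0662.
22. L. Yaroslavtseva, On non-polynomial lower error bounds for adaptive strong approximation of SDEs, *J. Complexity* 42 (2017).
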